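\documentclass[12pt,reqno,english]{smfart}
\usepackage{amsmath,amssymb}
\usepackage[english]{babel}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corol}[thm]{Corollary}
\newtheorem{nota}[thm]{Notation}

\def\Zm{{\mathbb Z}}\def\Qm{{\mathbb Q}}\def\Fm{{\mathbb F}}
\def\Lm{{\mathbb L}}\def\Cm{{\mathbb C}}\def\Xm{{\mathbb X}}
\def\EC{{\mathcal E}}\def\FC{{\mathcal F}}\def\GC{{\mathcal G}}
\def\HC{{\mathcal H}}\def\IC{{\mathcal I}}\def\LC{{\mathcal L}}
\def\MC{{\mathcal M}}\def\OC{{\mathcal O}}\def\PC{{\mathcal P}}
\def\ZC{{\mathcal Z}}\def\nf{{\mathfrak n}}\def\mf{{\mathfrak m}}
\def\Bun{\mathrm{Bun}}\def\Iw{\mathrm{Iw}}\def\BC{\mathrm{BC}}
\def\Des{\mathrm{Des}}\def\Kos{\mathrm{Kos}}\def\Cone{\mathrm{Cone}}
\def\Fib{\mathrm{Fib}}\def\st{\mathrm{st}}\def\gr{\mathrm{gr}}
\def\val{\mathrm{val}}\def\sh{\mathrm{Sh}}
\def\rem{\smallskip\noindent\textit{Remark.~}}

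\begin{document}

\title[Coxeter congruence implies cohomology torsion]{Coxeter congruence implies cohomology torsion for Rapoport-Zink spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Boyer proved that the integral $l$-adic cohomology of the Lubin-Tate tower is torsion free. We show that, among the Rapoport-Zink towers of simple $p$-divisible groups, this property characterizes the Lubin-Tate tower and its dual. For a group of height $d$, and whenever $p$ has order at least $d$ modulo $l$, we compute all the integral cohomology groups at Iwahori level. They are free if this order exceeds $d$. If it equals $d$, their torsion is a sum of copies of $\Zm_l/(p^d-1)$, counted by lattice paths.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Two freeness theorems govern the integral $l$-adic cohomology of the Shimura varieties of Kottwitz-Harris-Taylor type, whose signature is $(1,d-1)$. The first is global: torsion disappears after localization at a suitable maximal ideal $\mf$ of the Hecke algebra. Boyer proves this in \cite{boyer-free} when the Galois representation $\overline\rho_\mf$ is irreducible and $[F(\zeta_l):F]>d$, where $F$ is the reflex field. The second is local and needs no localization: by \cite{boyer-duke}, the cohomology of the Lubin-Tate tower is torsion free for every $l\neq p$. Local freeness of this kind, in the case of characters, is an input of \cite{boyer-free}.

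The global statement has been obtained in other signatures for generic $\mf$, cf. \cite{cs,koshikawa,yz}. The Lubin-Tate tower is then replaced by other Rapoport-Zink towers, and one may ask whether local freeness also persists. The integral results of \cite{koshikawa,hamann,zou} on these towers concern generic parameters, which excludes that of the Steinberg representation. We know of no earlier example of torsion. In this work we answer the question for all simple $p$-divisible groups.

\smallskip
\noindent\textbf{\textit{Theorem A}} --- \textit{Let $\Xm$ be a simple $p$-divisible group over $\overline\Fm_p$, of height $d$ and dimension $0<r<d$. The compactly supported $\Zm_l$-cohomology of its Rapoport-Zink tower is torsion free for all $l\neq p$ if and only if $r=1$ or $r=d-1$. For every other $r$, there is torsion in degree $r(d-r)+1$ as soon as $p$ has order $d$ modulo $l$.}
\smallskip

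Following Dat \cite{dat}, who studied the Lubin-Tate tower under this condition on $l$, we call it the Coxeter congruence. Once $p$ is fixed, every prime $l$ modulo which $p$ has order different from $1,2,3,4,6$ is therefore a torsion prime of some Rapoport-Zink space.

Theorem A follows from a closed formula, valid over any finite extension $K/\Qm_p$ with residue field $\Fm_q$. Identify $\Zm/d$ with $\{0,\dots,d-1\}$. For a subset $S$ with $r$ elements, for $j\in\Zm/d$ and for $h\in\Zm$, set
$$H_S(j)=d\cdot\sharp\{i\in S: i<j\}-rj,\qquad A_S(h)=\{j: H_S(j)>h\},$$
$$\delta_S(h)=\sum_{j\in A_S(h)}\Bigl(2\Bigl\lceil\frac{H_S(j)-h}{d}\Bigr\rceil-1\Bigr).$$
For a total order $\prec$ on $\Zm/d$, set $\Des(\prec)=\{j\in\Zm/d: j\prec j-1\}$. Finally let $\MC^{(0)}_\Iw$ be the height zero part of the Rapoport-Zink space of Iwahori level, cf. \S\ref{para-rz}.

\smallskip
\noindent\textbf{\textit{Theorem B}} --- \textit{Let $d\geq3$, let $0<r<d$ be prime to $d$, and suppose that $q$ has order at least $d$ modulo $l$. Then for every $i\in\Zm$,
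$$H_c^{r(d-r)+i}(\MC^{(0)}_\Iw,\Zm_l)\simeq\Zm_l^{\,b_i}\oplus\bigl(\Zm_l/(q^d-1)\bigr)^{t_i},$$
where
\begin{itemize}
\item $b_i$ is the number of pairs $(S,\prec)$ with $\Des(\prec)\setminus\{0\}=A_S(0)$ and $\delta_S(0)=i$;
\item $t_i$ is the number of triples $(S,\prec,h)$, with $h$ a positive multiple of $d$, such that $\Des(\prec)=A_S(h)$ and $\delta_S(h)=i$.
\end{itemize}}

For $(r,d)=(2,5)$, the ranks in degrees $6,\dots,12$ are $2,13,22,13,1,0,1$, and there is a single torsion summand. For instance, when $K=\Qm_2$,
$$H^7_c(\MC_\Iw^{(0)},\Zm_{31})\simeq\Zm_{31}^{13}\oplus\Zm/31.$$
On the global side, we deduce that the basic stratum of a unitary Shimura variety of signature $(r,d-r)$ has torsion at every maximal ideal in the support of its cohomology, whether or not $\overline\rho_\mf$ is irreducible, cf. corollary \ref{coro-global}.

\rem The hypothesis on the order of $q$ has two uses.
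\begin{itemize}
\item The $d$ Frobenius eigenvalues of the Steinberg parameter stay distinct modulo $l$, which splits the Hecke operators.
\item Division algebras of index less than $d$ have maximal compact subgroups of pro-order prime to $l$.
\end{itemize}
We prove nothing when this order is less than $d$. At levels deeper than $\Iw$ we obtain the existence of torsion, but no formula. What we claim as new is the integral structure. Over $\overline\Qm_l$, alternating sums of the cohomology are studied in \cite{shin,hkw}, and the individual groups fall within the categorical local Langlands program, cf. \cite{hansen,nguyen}.

\smallskip
We work on the stack of vector bundles on the Fargues-Fontaine curve, and we argue in four steps.

(1) The cohomology of $\MC_\Iw$ is a stalk of a Hecke operator applied to an Eisenstein sheaf. We cut it into stalks of Eisenstein sheaves indexed by the pairs $(S,\prec)$. The filtration used here is Hamann's \cite{hamann}, after Braverman and Gaitsgory, and so is the idea of splitting it through the Weil group.

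(2) A computation in rank two tells how these stalks vary when one vertex of the path $H_S$ is moved, cf. proposition \ref{prop-exchange}.

(3) Such moves reduce us to the cohomology of a punctured disc, cf. lemma \ref{lem-farey}. The underlying recursion on Farey neighbours is familiar from the Hall algebra of an elliptic curve \cite{bs}.

(4) Under the Coxeter congruence, some of the moves involve an unknown scalar dividing $q^d-1$. We determine it in \S\ref{para-cycle} from the fact that an $l$-Sylow subgroup of $\Fm_{q^d}^\times$ acts freely on the relevant spaces. Their cohomology complexes are then perfect, by the argument of Deligne and Lusztig \cite{dl}. This scalar produces the torsion.

\section{Recalls from \cite{fs}}

Throughout, $d\geq3$ and the order $e$ of $q$ modulo $l$ satisfies $e\geq d$. In particular $l>d$. We write $\Lambda=W(\overline\Fm_l)$.

\subsection{Sheaves on $\Bun_n$}

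Our coefficient ring $R$ is either a $\Lambda$-algebra killed by a power of $l$, or a power series ring over $\Lambda$ with maximal ideal $\nf$. A sheaf is an object of the derived \'etale category. In the second case it is a compatible system of such objects over the rings $R/\nf^k$, and all functors are defined by passing to the limit, cf. \cite[\S26]{ecod}.

Let $\Bun_n$ be the stack, over $\overline\Fm_q$, of rank $n$ bundles on the Fargues-Fontaine curve of $K$. The \emph{class} of a bundle is the pair (rank, degree). For a primitive class $\alpha=(n,a)$, the only semistable bundle is the stable bundle $\EC_\alpha=\OC(a/n)$. Its endomorphism algebra $D_\alpha$ is a central division algebra of index $n$, and $[*/D_\alpha^\times]$ is open in $\Bun_n$.

\begin{nota}
For a sheaf $\FC$ on a component of primitive class $\alpha$, we denote by $\FC^\st$ its restriction to $[*/D_\alpha^\times]$. For $t\in R^\times$ and a family of bundles $\EC$, we denote by $\Lm_t(\EC)$, or $\Lm_t$, the rank one local system attached to the $K^\times$-torsor $\det\EC$ and to the character $t^{\val}$.
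\end{nota}

The system $\Lm_t(\EC)$ is multiplicative in $t$ and in exact sequences.

\begin{lemma}\label{lem-disc}
There is $Q\in\{q,q^{-1}\}$, depending only on conventions, with the following property. Let $\HC$ be a family of bundles which is pointwise isomorphic to $\OC(1/h)$. Let $\pi$ be the structure map of its space of sections $\BC(\HC)$, or of a torsor under $\BC(\HC)$. Then $\pi_!R\simeq\Lm_Q(\HC)[-2]$.
\end{lemma}

\begin{proof}
The space $\BC(\OC(1/h))$ is the universal cover of the one dimensional formal $\OC_K$-module of height $h$, hence a perfectoid open disc \cite[II.2.5]{fs}. So $\pi_!R$ is a rank one local system in degree $2$, given by the action of the structure group on $H^2_c$. Translations act trivially, since they form a connected group. An endomorphism whose reduced norm has valuation $m$ is an isogeny of degree $q^m$, and its pullback is multiplication by $q^m$.
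\end{proof}

\subsection{Hecke operators and parameters}\label{para-hecke}

Consider the stack of inclusions $\EC\subset\EC'\subset\EC(z)$ of rank $n$ bundles, where $z$ is a divisor of degree one and $\EC'/\EC$ has rank $r$ on $z$. Let $h_1,h_2$ be the maps to $\EC$ and to $(\EC',z)$, and put
$$T^{(r)}=h_{2,!}h_1^*[r(n-r)],\qquad T=T^{(1)}.$$
We use the following results.
\begin{itemize}
\item[(H1)] Up to Tate twists, $T$ and $T^{(r)}$ are the Hecke operators of $V$ and $\bigwedge^rV$, where $V$ is the standard representation or its dual. The functor $T$ carries an action of the Weil group $W_K$. Its iterate $T^r$ carries an action of $W_K^r$, and a compatible action of $\mathfrak S_r$ permuting the factors \cite[IX.0.1]{fs}. For $r<l$, the sign-isotypic summand of $T^r$ is thus $T^{(r)}$.
\item[(H2)] Excursion operators act centrally on sheaves and commute with Hecke operators \cite[IX.5]{fs}. The semisimple parameters which they attach to irreducible representations of $GL_n(K)$ and $D_\alpha^\times$ are compatible with reduction modulo $l$, with class field theory and with parabolic induction \cite[IX.5--IX.7]{fs}.
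\item[(H3)] For an irreducible $\overline\Qm_l$-representation of $D_\alpha^\times$, this parameter is the semisimplification of the usual one \cite[theorem 1.0.3]{hkw}. It therefore has the form $\sigma\oplus\sigma(1)\oplus\dots\oplus\sigma(k-1)$ with $\sigma$ irreducible.
\end{itemize}
We fix a Frobenius element $\phi\in W_K$ acting by $q$ on $H^2_c$ of the affine line.

\subsection{Rapoport-Zink spaces}\label{para-rz}

Fix $0<r<d$ prime to $d$. Put $N=r(d-r)$ and $D=D_{(d,r)}$, and choose a uniformizer $\Pi$ of $D$. Let $\MC_\infty$ be the space over $\Cm_p$ of the inclusions $\OC^d\subset\OC(r/d)$ of the above type. For an open compact subgroup $I$ of $GL_d(K)$, put $\MC_I=\MC_\infty/I$. When $K=\Qm_p$, this is the Rapoport-Zink tower of a simple $p$-divisible group of height $d$ and dimension $r$ \cite[theorem 24.2.5]{sw}.

The valuation of the determinant gives a decomposition $\MC_I=\coprod_{m\in\Zm}\MC_I^{(m)}$, and $\Pi^\Zm$ permutes the pieces simply transitively. Hence
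$$R\Gamma_c(\MC_I^{(0)})\simeq\Cone\bigl(\Pi-1\mid R\Gamma_c(\MC_I)\bigr).$$
For $I$ pro-$p$, the complex $R\Gamma_c(\MC_I,\Zm_l)$ is a compact complex of smooth $D^\times$-modules \cite[IX.3.1]{fs}, so $R\Gamma_c(\MC_I^{(0)},\Zm_l)$ is perfect over $\Zm_l$. The Iwahori subgroup $\Iw$ has pro-order prime to $l$. Thus the same holds for $I=\Iw$, and the cohomology at level $\Iw$ is a direct summand of the cohomology of the tower.

\section{About Eisenstein sheaves}

\subsection{Products and their stalks}

For classes $\alpha=(n_1,a_1)$ and $\beta=(n_2,a_2)$, put $\langle\alpha,\beta\rangle=n_1a_2-n_2a_1$. Consider the stack of extensions $0\to\EC_1\to\EC\to\EC_2\to0$ with $\EC_1,\EC_2$ of classes $\alpha,\beta$. Let $\mathfrak p$ and $\mathfrak q$ be its maps to $\EC$ and to $(\EC_1,\EC_2)$. The functor $\mathfrak p_!$ is defined and satisfies base change, cf. \cite{hhs}. For sheaves $\FC,\GC$ on the components $\alpha,\beta$, set
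$$\FC\star\GC=\mathfrak p_!\mathfrak q^*\bigl(\FC\boxtimes(\GC\otimes\Lm_{Q^{-n_1}})\bigr)[\langle\alpha,\beta\rangle].$$
This product is $R$-linear and exact in each variable, and it is associative by base change.

\begin{nota}
For $x\in R^\times$ and $a\in\Zm$, we denote by $[x;a]$ the sheaf $\Lm_x$ on the degree $a$ component of $\Bun_1$. For $y\in R$, we denote by $\Kos(y)$ the complex $R\xrightarrow{y}R$ in degrees $-1,0$.
\end{nota}

Thus $[x_1;a_1]\star\dots\star[x_n;a_n]$ is the $!$-image, from the stack of complete flags with $\deg\gr_i=a_i$, of
$$\bigotimes_i\Lm_{x_iQ^{1-i}}(\gr_i)\Bigl[\sum_i(2i-n-1)a_i\Bigr].$$

\begin{lemma}\label{lem-farey}
Suppose that $\langle\alpha,\beta\rangle=1$ and $n_1<e$. Suppose also that $\FC^\st=\Lm_t\otimes M_1$ and $\GC^\st=\Lm_u\otimes M_2$, with $M_1,M_2$ perfect over $R$. Put $M=M_1\otimes^L_RM_2$. There is a distinguished triangle
$$\Lm_{uQ^{-n_1}}\otimes M\otimes\Kos(u-Q^{n_1}t)\to(\FC\star\GC)^\st\to\Lm_u\otimes M\otimes\Kos(t-Q^{n_2}u)[-1].$$
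\end{lemma}

\begin{proof}
Put $n=n_1+n_2$ and $\EC=\EC_{\alpha+\beta}$, and let $\mu_\alpha<\mu_\beta$ be the slopes of $\alpha,\beta$. As $(\alpha,\beta)$ is a basis of $\Zm^2$, no class of rank less than $n$ has slope strictly between $\mu_\alpha$ and $\mu_\beta$. By stability of $\EC$, its subsheaves of rank less than $n$ have slope $\leq\mu_\alpha$, and its quotient bundles of rank less than $n$ have slope $\geq\mu_\beta$.

It follows that every subbundle $\EC_1$ of class $\alpha$ is stable with stable quotient. Moreover every non zero map $\EC_\alpha\to\EC$ is an isomorphism onto such a subbundle. Indeed its image has slope $\geq\mu_\alpha$, with equality only if the map is injective, while the saturation of the image has slope $\leq\mu_\alpha$.

The space of these subbundles is therefore $Y=\widetilde Y/D_\alpha^\times$, where $\widetilde Y=\BC(\HC)\setminus\{0\}$ and $\HC=\mathcal Hom(\EC_\alpha,\EC)$ is semistable of degree $1$. We may assume $M=R$. We must then compute $R\Gamma_c(Y,-)[1]$ on
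$$\Lm_{uQ^{-n_1}}(\EC)\otimes\Lm_c(\EC_1),\qquad c=tQ^{n_1}u^{-1}.$$
Lemma \ref{lem-disc} and excision give a $D_\alpha^\times\times D_{\alpha+\beta}^\times$-equivariant triangle
$$R[-1]\to R\Gamma_c(\widetilde Y,R)\to\Lm_{Q^{n_1}}(\EC)\otimes\Lm_{Q^{-n}}(\EC_\alpha)[-2].$$
Since $n_1<e$, the group $\OC_{D_\alpha}^\times$ has pro-order prime to $l$. It acts trivially on the outer terms, so $\widetilde Y/\OC_{D_\alpha}^\times$ has the same cohomology as $\widetilde Y$. This quotient is an \'etale $\Zm$-torsor over $Y$, so we pass to $Y$ by taking derived coinvariants under $\Zm$. The two outer terms then give $\Kos(c-1)$ and $\Kos(cQ^{-n}-1)$, with the stated twists and shifts.
\end{proof}

\begin{lemma}\label{lem-rank2}
For $x,x'\in R^\times$ there is a morphism
$$[x;0]\star[x';1]\longrightarrow[x';1]\star[x;0]$$
whose fibre is the extension by zero of $([x;0]\star[x';1])^\st$. Its target is the extension by zero of a shifted rank one local system on the stratum of $\OC\oplus\OC(1)$.
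\end{lemma}

\begin{proof}
The source is extended by zero from the open substack whose two points are $\OC(1/2)$ and $\OC\oplus\OC(1)$. On the stratum of the second point, let $0\to\LC_1\to\EC\to\LC_0\to0$ be the Harder-Narasimhan sequence. By definition, the target is the extension by zero of $\Lm_{x'}(\LC_1)\otimes\Lm_{xQ^{-1}}(\LC_0)[-1]$.

The line subbundles of degree $0$ of $\EC$ are the splittings of this sequence. They form a torsor under $\BC(\LC_1\otimes\LC_0^{-1})$. By lemma \ref{lem-disc}, the source restricts on this stratum to
$$\Lm_x(\LC_0)\otimes\Lm_{x'Q^{-1}}(\LC_1)\otimes\Lm_Q(\LC_1\otimes\LC_0^{-1})[-2][1],$$
which is the same sheaf. We conclude by excision.
\end{proof}

\subsection{Splitting of the Hecke operator}

Over $\Qm_p$, the next lemma is a case of the filtered eigensheaf property of \cite{hamann}. We prove it in order to fix the normalizations.

\begin{lemma}\label{lem-hecke}
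Let $\FC=[x_1;a_1]\star\dots\star[x_n;a_n]$. For $S\subset\{1,\dots,n\}$, let $\FC_S$ be the product obtained by adding $1$ to the $a_i$ with $i\in S$.
\begin{itemize}
\item[(a)] $T^{(r)}\FC$ has a finite filtration whose graded parts are shifts of the $\FC_S$ with $\sharp S=r$, each occurring once.
\item[(b)] For $r=1$ the graded parts are the $\FC_{\{m\}}$, without shift. The filtration is $W_K$-equivariant, and $\phi$ acts on $\FC_{\{m\}}$ by $q^{n-1}x_m^\eta$, for a fixed sign $\eta$.
\end{itemize}
\end{lemma}

\begin{proof}
By base change, $T^{(r)}\FC$ is a $!$-image from the stack of pairs formed by a flag $\EC_\bullet$ and an inclusion $\EC\subset\EC'$. Stratify this stack by the Schubert position $S$ of $\EC'/\EC$ in $\EC(z)/\EC$. On the stratum $S$, the $\EC'_i=\EC'\cap\EC_i(z)$ form a flag of $\EC'$. Its graded parts are $\gr_i(z)$ for $i\in S$ and $\gr_i$ otherwise.

Conversely, we recover the pair from $(\EC'_\bullet,z)$ and from the subspace $\EC/\EC'(-z)$ of $\EC'|_z$, which runs through a Schubert cell. So the stratum is a bundle of affine spaces over the stack of the $(\EC'_\bullet,z)$. This proves (a).

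For $S=\{m\}$, the cell consists of the hyperplanes containing $\EC'_{m-1}|_z$ but not $\EC'_m|_z$, and it has dimension $n-m$. The resulting shift is $n-1-2(n-m)=2m-n-1$, as required.

On the space of divisors, $\phi$ acts on $\Lm_t(\OC(-z))$ by $t^\eta$ for a fixed $\eta=\pm1$, because the associated $K^\times$-torsor is the Lubin-Tate one \cite[II.2]{fs}. Hence $\phi$ acts on $\FC_{\{m\}}$ by
$$q^{n-m}(x_mQ^{1-m})^\eta=q^{n-1}x_m^\eta\,\epsilon^{m-1},\qquad\epsilon=(qQ^\eta)^{-1}\in\{1,q^{-2}\}.$$

To see that $\epsilon=1$, take $R=\overline\Fm_l$ and $x'/x\notin q^\Zm$. Lemmas \ref{lem-farey} and \ref{lem-rank2} give $[x;0]\star[x';1]\simeq[x';1]\star[x;0]$. Apply $T$. On the left, the non zero sheaf $[x;1]\star[x';1]$ is a direct summand on which $\phi=qx^\eta$. On the right, $(\phi-qx'^\eta)(\phi-q\epsilon x^\eta)$ is nilpotent. So $\epsilon\equiv1$ modulo $l$, and $\epsilon=1$ since $e\geq3$.
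\end{proof}

Suppose now that $R$ is a power series ring and that the $x_m$ are distinct modulo $\nf$. Consider the thick subcategory generated by the products of the $[x_m;a_m]$, taken in all orders and with all degrees. On it, $\prod_m(\phi-q^{n-1}x_m^\eta)$ acts nilpotently on each $T\FC$. We thus get a decomposition into $R$-linear exact functors
$$T=\bigoplus_mT_{x_m},$$
where $T_{x_m}$ replaces the factor $[x_m;a_m]$ of a product by $[x_m;a_m+1]$. Twisting bundles by $\OC(-1)$ gives another functor $\tau$, which lowers all the degrees by one. Compositions of these functors realize every translation of the degrees.

\subsection{Exchange relations}

Let $R$ be a power series ring and let $x,x'\in R^\times$ be distinct modulo $\nf$. Put
$$\PC(a,a')=[x;a]\star[x';a'],\qquad\PC'(a,a')=[x';a']\star[x;a].$$

\begin{prop}\label{prop-exchange}
Let $a,a'\in\Zm$.
\begin{itemize}
\item[(a)] If $x'/x\not\equiv q^{\pm1}$ modulo $\nf$, then $\PC(a,a')\simeq\PC'(a,a')$.
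\item[(b)] Suppose that $y=x'-Qx$ is a non zero element of $\nf$. There are morphisms $f:\PC(a,a')\to\PC'(a,a')$ and $g:\PC'(a,a')\to\PC(a,a')$ such that $fg$ is multiplication by a divisor of $y$, together with distinguished triangles
$$\Cone(g)\to\PC(a-1,a'+1)\to\PC'(a-1,a'+1),$$
$$\PC'(a+1,a'-1)\to\PC(a+1,a'-1)\to\Fib(f).$$
\end{itemize}
\end{prop}

\begin{proof}
Using $T_x$, $T_{x'}$ and $\tau$, it suffices to treat $(a,a')=(0,1)$. Then (a) follows from lemmas \ref{lem-farey} and \ref{lem-rank2}.

In case (b), the element $x-Qx'$ is a unit since $e\geq3$. Let $\ZC$ be the extension by zero of $\Lm_x\otimes R/y$ from the stable locus of class $(2,1)$. The same two lemmas, applied to $(x,x')$ and then to $(x',x)$, give triangles
$$\ZC\to\PC(0,1)\xrightarrow{f}\PC'(0,1),\qquad\PC'(1,0)\xrightarrow{g^+}\PC(1,0)\to\ZC.$$
As $\ZC=\Fib(f)$, this gives the second triangle of the statement.

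The functor $\Phi=\tau T_{x'}^2$ translates the degrees by $(-1,1)$. Put $g=\Phi(g^+)$. Then $\Cone(g)\simeq\Phi(\ZC)\simeq\Fib(\Phi f)$, which gives the first triangle.

By lemma \ref{lem-rank2}, the endomorphism $fg$ of $\PC'(0,1)$ is a scalar $c\in R$, and $f$ is an isomorphism at the point $\OC\oplus\OC(1)$. The stalk of $\Cone(g)$ at this point is therefore a shift of $\Kos(c)$. Since $y$ kills $\ZC$, it kills $\Phi(\ZC)$, and so $c$ divides $y$.
\end{proof}

\section{Coxeter congruence implies torsion}

We now compute the stalks at stable bundles of products whose parameters form a segment. In \S\ref{para-moves} we translate proposition \ref{prop-exchange} into moves on a lattice path. In \S\ref{para-segment} we treat segments of length less than $e$, where no torsion appears. In \S\ref{para-cycle} we treat segments of length $e$, which close up into a cycle. The theorems are deduced in \S\ref{para-final}.

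\subsection{Moves on lattice paths}\label{para-moves}

Fix $\zeta\in\overline\Fm_l^\times$, with Teichm\"uller lift $[\zeta]$, and put
$$R=\Lambda[[X_0,\dots,X_{d-1}]],\qquad x_i=[\zeta]Q^i(1+X_i),\qquad y_j=x_j-Qx_{j-1}.$$
If $e=d$ the indices are read modulo $d$. We consider two kinds of sets of indices $\Delta$.
\begin{itemize}
\item A \emph{segment} is a set $[s,s+n)$ of $n<e$ consecutive indices. Its \emph{nodes} are $s+1,\dots,s+n-1$.
\item If $e=d$, the \emph{cycle} is $\Zm/d$. All its elements are nodes, and we put $s=0$ and $n=d$.
\end{itemize}
A node $j$ stands for the link between the indices $j-1$ and $j$. These are the only pairs in $\Delta$ whose parameters have ratio $q^{\pm1}$ modulo $\nf$.

The \emph{descent set} of a total order on $\Delta$ is the set of nodes $j$ such that $j\prec j-1$. For a segment, every set of nodes occurs. For the cycle, the sets which occur are the proper non empty ones.

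\begin{nota}
Let $\nu\in\Zm^\Delta$ have sum $a$ prime to $n$. For an order with descent set $A$, let $\FC$ be the product of the $[x_i;\nu_i]$ taken in this order. We put
$$C(A,\nu)=\FC^\st,\qquad H(j)=n\sum_{s\leq i<j}\nu_i-a(j-s),$$
$$\delta(h)=\sum_{H(j)>h}\Bigl(2\Bigl\lceil\frac{H(j)-h}{n}\Bigr\rceil-1\Bigr),$$
where the last sum is over nodes.
\end{nota}

Two orders with the same descent set differ by a sequence of exchanges of adjacent unlinked indices. By proposition \ref{prop-exchange} (a), the complex $C(A,\nu)$ is therefore well defined up to isomorphism. Note that the $H(j)$, for $s\leq j<s+n$, represent each class modulo $n$ once.

\begin{lemma}\label{lem-vanish}
Suppose $C(A,\nu)\neq0$. For a segment, we then have $A=\{j:H(j)>0\}$. For the cycle, we have $H(j)>H(j')$ for all $j\in A$ and $j'\notin A$.
\end{lemma}

\begin{proof}
Let $[j,j')$ be a proper non empty arc of $\Delta$. Suppose that $j$ is in $A$ or is the left end of the segment, and that $j'$ is a node outside $A$ or is the right end $s+n$. There is then an order with descent set $A$ in which this arc comes first.

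If $C(A,\nu)\neq0$, the stable bundle thus has a subbundle of rank $\sharp[j,j')$ and degree $\sum_{i\in[j,j')}\nu_i$. By stability, $H(j')<H(j)$. Since $H$ vanishes at both ends of a segment, the lemma follows.
\end{proof}

Fix a node $j$ and a set of nodes $A'$ not containing $j$. For the cycle, assume that $A'\neq\emptyset$ and $A'\cup\{j\}\neq\Zm/d$. Let $\nu^{(k)}$ be obtained from $\nu$ by adding $k$ to $\nu_{j-1}$ and $-k$ to $\nu_j$. This adds $kn$ to $H(j)$ and does not change the other values of $H$. Put
$$P_k=C(A',\nu^{(k)}),\qquad P'_k=C(A'\cup\{j\},\nu^{(k)}).$$

\begin{lemma}\label{lem-move}
For every $k$ there are equivariant morphisms $f:P_k\to P'_k$ and $g:P'_k\to P_k$, such that $fg$ is a scalar dividing $y_j$, and distinguished triangles
$$\Cone(g)\to P_{k-1}\to P'_{k-1},\qquad P'_{k+1}\to P_{k+1}\to\Fib(f).$$
In particular:
\begin{itemize}
\item[(i)] if $P'_k=P'_{k+1}=0$, then $P_{k+1}\simeq P_k$;
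\item[(ii)] if $P'_k=P_{k+1}=0$, then $P'_{k+1}\simeq P_k[-1]$;
\item[(iii)] if $P_k=P_{k+1}=0$, then $P'_{k+1}\simeq P'_k[-2]$.
\end{itemize}
\end{lemma}

\begin{proof}
The assumption on $A'$ ensures that there is an order with descent set $A'$ in which $j$ immediately follows $j-1$. Apply proposition \ref{prop-exchange} (b) to $(x_{j-1},x_j)$. Then multiply on both sides by the other factors and restrict to the stable locus.
\end{proof}

\subsection{The case of a segment}\label{para-segment}

We start with a remark on paths. Suppose that a node $j$ has $H(j)=-1$, and cut $[s,s+n)$ into $\Delta_1=[s,j)$ and $\Delta_2=[j,s+n)$. Their classes $\alpha,\beta$ satisfy $\langle\alpha,\beta\rangle=-H(j)=1$. Let $n_k$ and $H_k$ be the length and the height function of $\Delta_k$. Then, for every node $i$ of $\Delta_k$,
\begin{equation}\label{eq-ceil}
\lceil H_k(i)/n_k\rceil=\lceil H(i)/n\rceil.
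\end{equation}
Indeed $H_k/n_k-H/n$ is an affine function of $i$, with values $0$ and $1/n$ at the two ends of $\Delta_k$. Moreover $H(i)/n$ lies in $\frac1n\Zm\setminus\Zm$.

\begin{prop}\label{prop-segment}
Let $\Delta=[s,s+n)$ be a segment and let $A=\{j:H(j)>0\}$. Then
$$C(A,\nu)\simeq\Lm_{x_s}\otimes R/(y_{s+1},\dots,y_{s+n-1})\,[-\delta(0)].$$
\end{prop}

\begin{proof}
Add $n$ to one value $H(j)$. The integer $\delta(0)$ increases by $0$, $1$ or $2$, according to whether $H(j)$ stays negative, changes sign or stays positive. By lemma \ref{lem-vanish}, these are exactly the cases (i), (ii), (iii) of lemma \ref{lem-move}. So we may assume that $-n<H(j)<0$ for all nodes. Then $A=\emptyset$ and $\delta(0)=0$.

We argue by induction on $n$, the case $n=1$ being trivial. Cut $\Delta$ at the node $j$ with $H(j)=-1$. By (\ref{eq-ceil}), both halves are of the same special kind. Apply lemma \ref{lem-farey} with $t=x_s$ and $u=x_j$. The $y_i$ form a regular sequence, so $M$ is the quotient of $R$ by the $y_i$ for the nodes $i\neq j$.

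In $M$ we have $u-Q^{n_1}t=y_j$. On the other hand $t-Q^{n_2}u\equiv t(1-Q^n)$ is a unit, since $n<e$. Only the first term of the triangle remains, and it is the expected one.
\end{proof}

\subsection{The case of the cycle}\label{para-cycle}

Suppose that $e=d$ and that $\nu$ has sum $r$. For $j\in\Zm/d$, put
$$R_j=R/(y_i:i\neq j)\simeq\Lambda[[X_j]].$$
In $R_j$ we have $y_j=(1-Q^d)x_j$, which is a unit times $q^d-1$. Let $\Gamma$ be the $l$-Sylow subgroup of a copy of $\Fm_{q^d}^\times$ in $\OC_D^\times$. Its order is also a unit times $q^d-1$ in $\Lambda$.

\begin{lemma}\label{lem-perfect}
If the total cohomology of $C(A,\nu)$ is finitely generated over $R$, then $C(A,\nu)$ is a perfect complex of $R[\Gamma]$-modules.
\end{lemma}

\begin{proof}
Up to a shift, $C(A,\nu)$ is the compactly supported cohomology of a space $Y$ of complete flags in $\OC(r/d)$, with values in an equivariant local system.

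Suppose that $\gamma\in\Gamma$ fixes a flag. It acts on the first line bundle by some $\lambda\in K^\times$. Then $\gamma-\lambda\in D$ is not injective, so $\gamma=\lambda$. As $q\not\equiv1$ modulo $l$, the group $K^\times$ has no element of order $l$, and $\gamma=1$.

Thus $\Gamma$ acts freely on $Y$. By the projection formula, $C(A,\nu)\otimes^L_{R[\Gamma]}\overline\Fm_l$ is a shift of the compactly supported cohomology of a local system on $Y/\Gamma$, so it is bounded. As $R[\Gamma]$ is a noetherian local ring, the lemma follows.
\end{proof}

For $h\in\Zm$, let $j(h)$ be the node such that $H(j(h))\equiv h$ modulo $d$.

\begin{prop}\label{prop-cycle}
Put $h_-=\max_{j\notin A}H(j)$ and $h_+=\min_{j\in A}H(j)$, and suppose that $0<h_+-h_-<d$. As a graded $R[\Pi]$-module, the cohomology of $C(A,\nu)$ is a direct sum $\bigoplus_{h_-\leq h\leq h_+}M_h$. The summand $M_h$ lies in degree $\delta(h)$. With $j=j(h)$, the element $\Pi$ acts on it by $x_j$, and
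$$M_h\simeq\begin{cases}R_j&\text{if }h=h_-\text{ or }h=h_+,\\ R_j/(q^d-1)&\text{if }h_-<h<h_+\text{ and }H(j)<h,\\ 0&\text{if }h_-<h<h_+\text{ and }H(j)>h.\end{cases}$$
\end{prop}

\begin{proof}
We argue by induction on $h_+-h_-$. The $x_{j(h)}$ which occur are distinct modulo $\nf$. So the $M_h$ are the generalized eigenspaces of $\Pi$, and they can be followed separately in long exact sequences. Let $j_\pm$ be the nodes of heights $h_\pm$.

\smallskip
(1) Suppose first that $h_+-h_-=1$. Cut the cycle into the segments $\Delta_1=[j_+,j_-)$ and $\Delta_2=[j_-,j_+)$. Choose an order with descent set $A$ in which $\Delta_1$ comes first.

Apply (\ref{eq-ceil}) to the path $H-h_+$, which starts at $j_+$. It shows that proposition \ref{prop-segment} applies to $\Delta_1$ and $\Delta_2$, and that the two shifts add up to $\delta(h_+)$. We now use lemma \ref{lem-farey} with $t=x_{j_+}$ and $u=x_{j_-}$. Modulo the $y_i$ for $i\neq j_\pm$, the two Koszul complexes are those of $y_{j_-}$ and $y_{j_+}$. We obtain a triangle
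$$\Lm_{x_{j_+}}\otimes R_{j_+}[-\delta(h_+)]\to C(A,\nu)\to\Lm_{x_{j_-}}\otimes R_{j_-}[-\delta(h_+)-1].$$
Since $j_+$ is the only node whose height is congruent to $h_+$, we have $\delta(h_-)=\delta(h_+)+1$. This settles the first case.

\smallskip
(2) Now choose $h_-<h<h_+$. The node $j=j(h)$ differs from $j_\pm$, and $H(j)=h+md$ with $m\neq0$. Write $\nu=\nu_0^{(m)}$, so that the node $j$ has height $h$ for $\nu_0$. Let $\delta_0$ be the function attached to $\nu_0$. We use lemma \ref{lem-move} for $\nu_0$ and $A'=A\setminus\{j\}$.

We have $h-d<h_-$ and $h+d>h_+$. By lemma \ref{lem-vanish}, it follows that $P'_k=0$ for $k<0$ and $P_k=0$ for $k>0$. Hence, for the maps $f:P_0\to P'_0$ and $g:P'_0\to P_0$,
\begin{equation}\label{eq-cone}
C(A,\nu)\simeq\begin{cases}\Cone(g)&\text{if }m<0,\\ \Fib(f)[1-2m]&\text{if }m>0.\end{cases}
\end{equation}

The induction hypothesis applies to $P_0$, with the interval $[h,h_+]$, and to $P'_0$, with the interval $[h_-,h]$. Their only common eigenvalue of $\Pi$ is $x_j$. In both complexes, its eigenspace is a copy of $R_j$ in degree $i=\delta_0(h)$. On these copies, $f$ and $g$ are scalars $f_0,g_0\in R_j$, and
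\begin{equation}\label{eq-div}
f_0g_0\text{ divides }q^d-1.
\end{equation}

\smallskip
(3) We claim that $q^d-1$ divides $g_0$. Note that $R_j^\times$ has no element of order $l$, so every $R$-linear action of $\Gamma$ on $R_j$ is trivial.

The function $\delta_0$ is non increasing. We have $\delta_0(h')>i$ for $h'<h$, because of the node $j$, and $\delta_0(h_+)<i$, because of the node $j_+$. Therefore:
\begin{itemize}
\item $P'_0$ has no cohomology in degrees less than $i$, and $H^i(P'_0)=R_j$;
\item $P_0$ has no cohomology in degrees greater than $i$, and $H^i(P_0)$ is the sum of $R_j$ and of an $l$-power torsion module.
\end{itemize}
By the first point, the generator $1\in H^i(P'_0)$ lifts to $H^i(\Gamma,P'_0)$. So its image $g_0\in H^i(P_0)$ lifts to $H^i(\Gamma,P_0)$.

By the second point and lemma \ref{lem-perfect}, we can represent $P_0$ by a bounded complex $L^\bullet$ of finite free $R[\Gamma]$-modules whose last term is $L^i$. Then $H^i(\Gamma,P_0)$ is a quotient of $(L^i)^\Gamma=\mathrm N L^i$, where $\mathrm N=\sum_{\gamma\in\Gamma}\gamma$. Hence $g_0\in\mathrm N\,H^i(P_0)$. The quotient of $H^i(P_0)$ by its $l$-power torsion is $R_j$, and $\mathrm N$ acts on it by $\sharp\Gamma$. This proves the claim.

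\smallskip
(4) By (\ref{eq-div}), $f_0$ is a unit and $g_0$ is a unit times $q^d-1$. So the $x_j$-eigenspace of $\Fib(f)$ is zero, and that of $\Cone(g)$ is $R_j/(q^d-1)$ in degree $i$. Each of the other eigenspaces comes from only one of $P_0$ and $P'_0$. It remains to read the degrees in (\ref{eq-cone}).

If $m<0$, then $\delta(h')=\delta_0(h')$ for $h\leq h'\leq h_+$, and $\delta(h')=\delta_0(h')-1$ for $h_-\leq h'<h$. If $m>0$, then $\delta(h')=\delta_0(h')+2m-1$ for $h<h'\leq h_+$, and $\delta(h')=\delta_0(h')+2m$ for $h_-\leq h'<h$. In both cases these are the shifts given by (\ref{eq-cone}).
\end{proof}

\subsection{Torsion classes for Rapoport-Zink spaces}\label{para-final}

Let $U$ be the unipotent radical of a Borel subgroup of $G=GL_d(K)$, and let $T^0$ be the maximal compact subgroup of its torus. For a smooth $\Lambda[G]$-module $V$, the map $V^\Iw\to(V_U)^{T^0}$ is an isomorphism. Indeed it is the localization at a strongly positive element of the Iwahori-Hecke algebra, and this element is invertible, cf. \cite{dat-types}. For $V=C_c^\infty(G)$ we get
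$$C_c^\infty(\Iw\backslash G)\simeq C_c^\infty(UT^0\backslash G).$$

Put $B=\Lambda[Z_1^{\pm1},\dots,Z_d^{\pm1}]$. Modulo $l^m$, the extension by zero of this representation to $\Bun_d$ is
$$\IC=[Z_1;0]\star\dots\star[Z_d;0],$$
with coefficients in $B/l^m$. Base change then gives a $D^\times$-equivariant isomorphism
\begin{equation}\label{eq-rz}
R\Gamma_c(\MC_\Iw,\Lambda/l^m)[N]\simeq(T^{(r)}\IC)^\st.
\end{equation}
In particular $B$ acts on the perfect $\Lambda$-complex $R\Gamma_c(\MC^{(0)}_\Iw,\Lambda)$, which is the direct sum of its completions at the maximal ideals of $B$.

\begin{lemma}\label{lem-support}
Suppose that (\ref{eq-rz}) has a non zero derived fibre at a point $(\zeta_1,\dots,\zeta_d)\in(\overline\Fm_l^\times)^d$. Then the $\zeta_i$ are, in some order, $\zeta,\zeta Q,\dots,\zeta Q^{d-1}$ for some $\zeta$.
\end{lemma}

\begin{proof}
Up to an unramified twist, the fibre of $\IC$ is the normalized principal series with parameters $\zeta_i$. Indeed, of the two possible signs for the power of $q$, only the usual normalization makes generic inductions symmetric in their parameters, and ours are symmetric by proposition \ref{prop-exchange} (a).

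Let $\rho$ be an irreducible $D^\times$-subquotient of the cohomology of the fibre. By (H2), its parameter is unramified, with Frobenius eigenvalues the $\zeta_i$ up to a common factor and a common inversion.

As $\rho$ has finite image, it occurs in the reduction of an irreducible $\overline\Qm_l$-representation. By (H3), its parameter is thus the semisimplified reduction of some $\sigma\oplus\dots\oplus\sigma(k-1)$. If $\dim\sigma=1$, we are done.

Otherwise, inertia acts on $\sigma$ through a non trivial cyclic $l$-group. So $\sigma$ is induced from a character of an unramified extension whose degree is a multiple of $e$. This forces $\dim\sigma=e=d$. The Frobenius eigenvalues then form a coset of $\mu_d(\overline\Fm_l)=q^\Zm$.
\end{proof}

The completion of $B$ at such a point is the ring $R$ of \S\ref{para-moves}. The $Z_i$ are sent to the $x_i$, listed in some order $\prec$. Take $\Delta=\{0,\dots,d-1\}$, which is a segment if $e>d$ and the cycle if $e=d$. Let $A$ be the descent set of $\prec$ on $\Delta$, and let $\mathbf 1_S$ be the indicator function of $S$.

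\begin{lemma}\label{lem-split}
Over $R$, we have $(T^{(r)}\IC)^\st\simeq\bigoplus_{\sharp S=r}C(A,\mathbf 1_S)$.
\end{lemma}

\begin{proof}
The sheaf $T^r\IC$ is the sum of the $T_{x_{m_1}}\cdots T_{x_{m_r}}\IC$, which are the joint generalized eigenspaces of the $r$ Frobenius elements. The group $\mathfrak S_r$ permutes freely the summands whose indices are pairwise distinct. By (H1), the right hand side is therefore a direct summand of the left hand side.

For $\nu=\mathbf 1_S$, consecutive values of $H=H_S$ differ by $d-r$ or $-r$. So $h_+-h_-<d$ in the case of the cycle. By lemma \ref{lem-vanish} and propositions \ref{prop-segment} and \ref{prop-cycle}, the derived reduction modulo $\nf$ of the right hand side has finite total dimension.

By lemma \ref{lem-hecke} (a), this dimension bounds that of the left hand side. The complementary summand thus vanishes modulo $\nf$, and so it vanishes.
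\end{proof}

\begin{proof}[Proof of theorem B]
It suffices to work over $\Lambda$. We must add up the cones of $\Pi-1$ on the complexes $C(A,\mathbf 1_S)$, over all $S$ and all the points of lemma \ref{lem-support}.

Suppose $e>d$. By proposition \ref{prop-segment}, $\Pi$ acts by $x_0$, so only $\zeta=1$ contributes. The pair $(S,\prec)$ contributes $\Lambda$ in degree $\delta_S(0)$ if $\Des(\prec)\setminus\{0\}=A_S(0)$, and nothing otherwise. This is the formula, since $q^d-1$ is a unit.

Suppose $e=d$. By proposition \ref{prop-cycle}, only $\zeta\in q^\Zm$ contributes. After renumbering we may take $\zeta=1$, and the points then correspond bijectively to the orders $\prec$. Only the summands $M_h$ with $j(h)=0$ survive, that is, those with $d\mid h$. On them $\Pi-1=X_0$ is injective.
\begin{itemize}
\item The value $h=0=H_S(0)$ lies in $[h_-,h_+]$ exactly when $\Des(\prec)\setminus\{0\}=A_S(0)$. It is then an end point, and contributes $\Lambda$.
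\item A non zero multiple $h$ of $d$ is not a value of $H_S$. It lies in $[h_-,h_+]$ exactly when $\Des(\prec)=A_S(h)$, and it is then an interior point. It contributes $\Lambda/(q^d-1)$ if $h>0$, and nothing if $h<0$.
\end{itemize}
In each case the degree is $\delta_S(h)$, which proves the formula.
\end{proof}

\begin{proof}[Proof of theorem A]
For $r=1$, the cohomology is torsion free by the main theorem of \cite{boyer-duke} and Poincar\'e duality. The case $r=d-1$ follows by duality of $p$-divisible groups.

Let $2\leq r\leq d-2$. As $r$ is prime to $d$, we have $d\geq5$ and $d\neq6$. By Zsigmondy's theorem, there is a prime $l$ modulo which $p$ has order $d$. By theorem B and \S\ref{para-rz}, it remains to check that $t_1>0$.

Let $S_0$ be the subset with $\sharp\{i\in S_0:i<j\}=\lceil rj/d\rceil$ for all $j$. Then $H_{S_0}$ takes the values $0,\dots,d-1$. Let $j$ be the node of height $1$. Since $r$ and $d-r$ are at least $2$, and no height is negative, we have $j-1\notin S_0$ and $j\in S_0$.

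Let $S$ be obtained from $S_0$ by replacing $j$ with $j-1$. Then $H_S(j)=d+1$ and the other heights are unchanged. So $A_S(d)=\{j\}$ and $\delta_S(d)=1$. The order $j\prec j+1\prec\dots\prec j-1$ has descent set $\{j\}$, hence $t_1>0$.
\end{proof}

\subsection{Torsion in the basic stratum}

Let $\sh$ be a Shimura variety defined as in \cite[\S1.2]{boyer-free}, but with signature $(r,d-r)$ in place of $(1,d-1)$. We assume that $2\leq r\leq d-2$ is prime to $d$. Let $p$ be totally split in the CM field, with the division algebra split above $p$. Take the level to be Iwahori at the place above $p$ which carries the signature, maximal at the other factors of $G(\Qm_p)$, and sufficiently small away from $p$. Let $\sh^{\mathrm{bas}}$ be the tube over $\Cm_p$ of the basic stratum.

\begin{corol}\label{coro-global}
Suppose that $p$ has order $d$ modulo $l$. Let $\mf$ be a maximal ideal of the unramified Hecke algebra away from $p$ such that $H_c^*(\sh^{\mathrm{bas}},\Zm_l)_\mf\neq0$. Then $H_c^{N+1}(\sh^{\mathrm{bas}},\Zm_l)_\mf$ has non trivial torsion.
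\end{corol}

\begin{proof}
By uniformization \cite[theorem 6.30]{rz}, we have $\sh^{\mathrm{bas}}\simeq\MC^{(0)}_\Iw\times^{\OC_D^\times}\Omega$. Here $\Omega$ is a profinite set on which $\OC_D^\times$ acts freely with finitely many orbits, and the Hecke correspondences act through $\Omega$. Hence
$$H^i_c(\sh^{\mathrm{bas}},\Zm_l)_\mf=\Theta\bigl(H^i_c(\MC^{(0)}_\Iw,\Zm_l)\bigr),$$
where $\Theta(M)=\bigl((M\otimes C^\infty(\Omega,\Zm_l))^{\OC_D^\times}\bigr)_\mf$ is an exact functor.

The complexes $C(A,\mathbf 1_S)$ were built by cones from unramified characters of $D^\times$. Apply lemmas \ref{lem-support} and \ref{lem-split} to the quotient $\MC_\Iw/p^\Zm$. We see that every irreducible $\OC_D^\times$-subquotient of $H^*_c(\MC^{(0)}_\Iw,\Zm_l)$ is the trivial module $\Fm_l$.

If $\Theta(\Fm_l)$ were zero, all the localized cohomology would vanish by Nakayama's lemma. So $\Theta(\Fm_l)\neq0$. By exactness, $\Theta$ does not kill the torsion submodule of $H_c^{N+1}(\MC^{(0)}_\Iw,\Zm_l)$, which is non zero since $t_1>0$.
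\end{proof}

\begin{thebibliography}{99}
\bibitem{boyer-free} P. Boyer, \emph{Galois irreducibility implies cohomology freeness for KHT Shimura varieties}, arXiv:1903.10999.
\bibitem{boyer-duke} P. Boyer, \emph{La cohomologie des espaces de Lubin-Tate est libre}, Duke Math. J. 172 (2023); arXiv:1309.1946.
\bibitem{bs} I. Burban, O. Schiffmann, \emph{On the Hall algebra of an elliptic curve, I}, Duke Math. J. 161 (2012).
\bibitem{cs} A. Caraiani, P. Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017).
\bibitem{dat-types} J.-F. Dat, \emph{Types et inductions pour les repr\'esentations modulaires des groupes $p$-adiques}, Ann. Sci. \'Ecole Norm. Sup. 32 (1999).
\bibitem{dat} J.-F. Dat, \emph{A geometric interpretation of the nilpotent part of local Langlands correspondence modulo $l$}, arXiv:1108.0808.
\bibitem{dl} P. Deligne, G. Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. 103 (1976).
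\bibitem{fs} L. Fargues, P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
\bibitem{hamann} L. Hamann, \emph{Geometric Eisenstein series, intertwining operators, and Shin's averaging formula}, arXiv:2209.08175.
\bibitem{hhs} L. Hamann, D. Hansen, P. Scholze, \emph{Geometric Eisenstein series I: finiteness theorems}, arXiv:2409.07363.
\bibitem{hansen} D. Hansen, \emph{Beijing notes on the categorical local Langlands conjecture}, preprint, 2023.
\bibitem{hkw} D. Hansen, T. Kaletha, J. Weinstein, \emph{On the Kottwitz conjecture for local shtuka spaces}, Forum Math. Pi 10 (2022).
\bibitem{koshikawa} T. Koshikawa, \emph{On the generic part of the cohomology of local and global Shimura varieties}, arXiv:2106.10602.
\bibitem{nguyen} K. H. Nguyen, \emph{On categorical local Langlands program for $GL_n$}, arXiv:2309.16505.
\bibitem{rz} M. Rapoport, Th. Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Studies 141, 1996.
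\bibitem{ecod} P. Scholze, \emph{\'Etale cohomology of diamonds}, arXiv:1709.07343.
\bibitem{sw} P. Scholze, J. Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Studies 207, 2020.
\bibitem{shin} S. W. Shin, \emph{On the cohomology of Rapoport-Zink spaces of EL-type}, Amer. J. Math. 134 (2012).
\bibitem{yz} X. Yang, X. Zhu, \emph{On the generic part of the cohomology of Shimura varieties of abelian type}, arXiv:2505.04329.
\bibitem{zou} K. Zou, \emph{Categorical local Langlands for $GL_n$ for parameters of Langlands-Shahidi type with integral coefficients}, arXiv:2504.06499.
\end{thebibliography}

\end{document}
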